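\documentclass[11pt,a4paper]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{remark}{Remark}
\newcommand{\Holant}{\operatorname{Holant}}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\unsat}{\operatorname{unsat}}
\newcommand{\eps}{\varepsilon}
\newcommand{\e}{\mathrm{e}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}

\title{Approximability of symmetric Boolean Holant problems is undecidable}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the approximation complexity of Boolean Holant problems has no effective classification, even for a single symmetric constraint function with non-negative weights. From a Turing machine we compute such a function $f$. If the machine runs forever, the Holant polynomials of $f$ have a common zero-free neighbourhood of $[0,1]$, and $\Holant(f)$ has a fully polynomial-time approximation scheme. If it halts, zeros accumulate on $[0,1]$, and the partition function is NP-hard to approximate within an exponential factor. Exact counting for the same problems, by contrast, has an explicit dichotomy. The proof writes a subgroup test of Bowen, Chapman, Lubotzky and Vidick into the difference between the free energies of two phases of $f$.
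\end{abstract}

\maketitle

\section{Introduction}

Counting problems over the Boolean domain are usually the first to be classified. For approximation, there is an explicit trichotomy for unweighted Boolean counting CSPs \cite{DGJ10}, and anti-ferromagnetic 2-spin systems are governed by the tree uniqueness threshold \cite{LLY13,SS14}. For exact counting, Boolean Holant problems \cite{Val08,CLX11} are now fully understood. The dichotomies for symmetric \cite{CGW16} and for non-negative functions \cite{LW18} have recently been extended to all algebraic complex-valued functions, with a decidable criterion \cite{LMW26}.

This paper concerns the approximation of Holant problems in their most basic form. A symmetric Boolean function of arity $d$ is given by its \emph{signature} $f=[f_0,\dots,f_d]$, where $f_k$ is the value on inputs of Hamming weight $k$. For a $d$-regular graph $G=(V,E)$, the \emph{Holant polynomial} is
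\[
 P_G(z):=\sum_{X\subseteq E}z^{|X|}\prod_{v\in V}f_{\deg_X(v)},
\]
and $\Holant(f)$ is the problem of computing $Z(G):=P_G(1)$. As is customary for Holant problems, graphs may have parallel edges and loops, and a loop adds two to the degree. We call $f$ \emph{zero-free} if some complex neighbourhood of $[0,1]$ contains no zero of $P_G$ for any $d$-regular $G$.

Guo, Liao, Lu and Zhang \cite{GLLZ18} set out to determine which non-negative symmetric signatures admit a fully polynomial-time approximation scheme, either deterministic (FPTAS) or randomised (FPRAS). Mainly by locating zeros, they handled almost all signatures that satisfy a second-order recurrence. They also handled all signatures of arity three, except those equivalent to counting perfect matchings. That problem was long the evident obstacle to a classification, and an FPRAS for it has now been given \cite{Ope26,LM26}. Other tractable families come from Markov chains \cite{JS89,JS93,McQ13,HLZ16}, log-concavity \cite{CG24,HLQZ25} and polymer models \cite{CFF22}. There is also a classification when all complex unary functions are freely available \cite{BG18}. It is therefore natural to expect a complete list of the tractable non-negative symmetric signatures.

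We show that no such list can be generated by an algorithm.

\begin{theorem}\label{thm:main}
There is an algorithm that, given a Turing machine $M$, outputs a symmetric Boolean signature $f$ with non-negative integer entries and the following properties.
\begin{itemize}
\item If $M$ does not halt, then $f$ is zero-free and $\Holant(f)$ has an FPTAS.
\item If $M$ halts, then $f$ is not zero-free, and for some $C>1$ it is NP-hard to approximate $Z(G)$ within a factor $C^{|V(G)|}$, even on loopless graphs.
\end{itemize}
\end{theorem}

\begin{theorem}\label{thm:undec}
Among symmetric Boolean signatures with non-negative integer entries, none of the following sets is recursively enumerable. In particular, each is undecidable.
\begin{enumerate}
\item The set of zero-free signatures.
\item The set of $f$ such that $\Holant(f)$ has an FPTAS, provided that $\mathrm{P}\ne\mathrm{NP}$.
\item The set of $f$ such that $\Holant(f)$ has an FPRAS, provided that $\mathrm{NP}\ne\mathrm{RP}$.
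\end{enumerate}
\end{theorem}

The first item is unconditional. It says that every checkable sufficient condition for zero-freeness misses some zero-free signature. This includes stability of the local polynomial after a holographic transformation, which is the condition used in \cite{GLLZ18}. The other two items say the same of every checkable condition for approximability. Theorem~\ref{thm:main} leaves open whether each $\Holant(f)$ falls into one of a few complexity classes, but a criterion separating the easy cases from the NP-hard ones cannot be decidable.

\subsection{Our techniques}

The model leaves little room for computation. There are no vertex types, the domain has two elements, and a vertex sees only how many of its edges are chosen. Moreover, the algorithm must work for every way of wiring the vertices together.

Our signatures have two phases. A \emph{light} vertex chooses a bounded number of its $d$ edges, and a \emph{heavy} vertex chooses all but a bounded number. Let $\Lambda(\Gamma)$ be the logarithm of the ratio between the all-heavy and the all-light partition functions of a graph $\Gamma$. The proof has three parts.
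\begin{itemize}
\item \emph{The sign of $\Lambda$ governs the complexity.} If $\Lambda(\Gamma)\le-c|V(\Gamma)|$ for all $\Gamma$ and $d$ is large, then $f$ is zero-free (Section~\ref{sec:zeros}). The methods of Barvinok \cite{Bar16} and Patel and Regts \cite{PR17} then give an FPTAS. The proof is a contour argument in the spirit of Pirogov--Sinai theory (see \cite{HPR20}), using the inductive method of Dobrushin \cite{Dob96}. Conversely, suitable graphs with $\Lambda>0$ are gadgets for NP-hardness (Section~\ref{sec:hard}).
\item \emph{Local rules are undecidable with a gap.} Bowen, Chapman, Lubotzky and Vidick \cite{BCLV24,BCV24} refuted the Aldous--Lyons conjecture by showing that it is undecidable whether a local test on finite permutation actions can be passed everywhere or must fail on a definite fraction of the points. This is our one deep external input. We restate it in terms of triangles in edge-coloured graphs (Section~\ref{sec:rules}).
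\item \emph{The function $\Lambda$ can be programmed.} This is the main new step (Section~\ref{sec:encode}). Colours are represented by edge multiplicities. The light phase is a dilute spin system, and the field felt by a vertex reveals both the multiplicities of its edges and the multiplicities between its neighbours. A small perturbation of the signature evaluates any chosen polynomial of this field. The heavy phase is the mirror image of the perturbed signature, so only the effect of the perturbation survives in $\Lambda$.
\end{itemize}

\section{Sparse signatures}\label{sec:sparse}

For a vertex set $S$, let $E(S)$ be the set of edges inside $S$ and $\partial S$ the set of edges leaving $S$. A \emph{polymer} is a non-empty connected set of edges $\gamma$, and $V(\gamma)$ is its set of vertices. We begin with a standard counting bound; compare \cite{KP86}. A family of sets is \emph{connected} if its intersection graph is connected.

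\begin{lemma}\label{lem:cells}
Consider a finite indexed family of non-empty finite sets, called cells, with weights $\omega(h)\ge0$. Suppose that $\sum_{h\ni u}\omega(h)\e^{|h|}\le1$ for every point $u$. Then for every $u$, the sum of $\prod_h\omega(h)$ over the empty subfamily and all connected subfamilies covering $u$ is at most $\e$.
\end{lemma}
\begin{proof}
We use induction on the maximum number of cells allowed in a subfamily. Let $\mathcal A$ be the set of cells of the subfamily that contain $u$. Each connected component of the remaining cells covers a point of $\bigcup\mathcal A$, and distinct components cover distinct points. So the sum is at most $\sum_{\mathcal A}\prod_{h\in\mathcal A}\omega(h)\e^{|h|}\le\exp\big(\sum_{h\ni u}\omega(h)\e^{|h|}\big)\le\e$.
\end{proof}

Taking edges as cells, in a graph of maximum degree at most $d$ we get
\begin{equation}\label{eq:count}
 1+\sum_{\gamma:\,v\in V(\gamma)}(\e^2d)^{-|\gamma|}\le\e .
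\end{equation}

Let $\Gamma$ have maximum degree at most $d$. For a complex sequence $a=(a_0,a_1,\dots)$ and complex edge weights $w$, define
\[
 Y_a(\Gamma;w):=\sum_{X\subseteq E(\Gamma)}\ \prod_{v\in V(\Gamma)}a_{\deg_X(v)}\prod_{e\in X}\frac{w_e}{d}.
\]
We omit $w$ when all weights are $1$. Fix $\theta:=10^{-6}$, and let $\|a\|:=\sup_k|a_k|\theta^{-k/2}$ and $\one:=(1,0,0,\dots)$. We call $a$ \emph{sparse} if $\|a-\one\|\le1/2$. Then $|a_k/a_0|\le\theta^{k/2}$ for all $k$.

\begin{lemma}\label{lem:sparse}
Let $a$ be sparse, let $|w_e|\le2$ for all $e$, and let $n=|V(\Gamma)|$.
\begin{enumerate}
\item If $a_0=1$ and $\wt(\gamma)$ is the term $X=\gamma$ of $Y_a(\Gamma;w)$, then $\sum_{\gamma:\,v\in V(\gamma)}|\wt(\gamma)|\,8^{|V(\gamma)|}\le1/100$ for every $v$.
\item $Y_a(\Gamma;w)\ne0$, and $Y_a(\Gamma;w)/(a_0Y_a(\Gamma-v;w))$ is within $1/100$ of $1$ for every $v$.
\item $|\partial\log Y_a(\Gamma;w)/\partial w_e|\le1/d$ for every $e$.
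\item If $\|a-\one\|\le1/8$ and $\|b\|\le1/8$, then
\[
 \log Y_{a+b}(\Gamma)-\log Y_a(\Gamma)=D(b)+O(n\|b\|^2)\quad\text{and}\quad D(b)=O(n\|b\|),
\]
with absolute implied constants. Here $D(b):=\sum_vY_a(\Gamma;v\leftarrow b)/Y_a(\Gamma)$, and $v\leftarrow b$ means that $b$ replaces $a$ at $v$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (1)--(3) we may scale so that $a_0=1$. We have $|\wt(\gamma)|\le(2\theta/d)^{|\gamma|}$ and $|V(\gamma)|\le2|\gamma|$. By \eqref{eq:count}, the sum in (1) is at most $128\theta\e^3<1/100$.

Expanding by the component of $X$ that contains $v$ gives
\begin{equation}\label{eq:rec}
 \frac{Y_a(\Gamma;w)}{Y_a(\Gamma-v;w)}=1+\sum_{\gamma:\,v\in V(\gamma)}\wt(\gamma)\frac{Y_a(\Gamma-V(\gamma);w)}{Y_a(\Gamma-v;w)}.
\end{equation}
By induction on $n$, the ratio on the right has modulus at most $2^{|V(\gamma)|}$. So (2) follows from (1).

Expanding by the component containing $e$ bounds the derivative in (3) by
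\[
 \frac{4\theta}{d}\sum_{\gamma\ni e}\Big(\frac{8\theta}{d}\Big)^{|\gamma|-1}.
\]
The set $\gamma-e$ consists of at most two polymers attached to the ends of $e$. By \eqref{eq:count}, the bound is at most $4\theta\e^2/d\le1/d$.

By (2), $\log Y_a(\Gamma)$ has a holomorphic branch on the set of sparse sequences, of modulus at most $n$. Cauchy's estimates in the direction $b$ give (4).
\end{proof}

\begin{definition}\label{def:two}
Let $K,L,d$ be positive even integers with $L>2K$ and $d>K+L$. Let $p$ and $q$ be sparse non-negative rational sequences, supported on the even indices up to $L$ and up to $K$ respectively, with $p_0=1$ and $p_L>0$. The associated \emph{two-phase signature} $f$ of arity $d$ is
\[
 f_k=p_kd^{-k/2}\quad(k\le L),\qquad f_{d-k}=q_kd^{-k/2}\quad(k\le K),
\]
with all other entries $0$. The \emph{bias} of a graph $\Gamma$ of maximum degree at most $d$ is
\[
 \Lambda(\Gamma):=\log Y_q(\Gamma)-\log Y_p(\Gamma).
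\]
\end{definition}

Given a set $X$ of edges, a vertex is \emph{light} if $\deg_X(v)\le L$ and \emph{heavy} if $\deg_X(v)\ge d-K$. In a $d$-regular graph $G$, the all-light terms of $Z(G)$ sum to $Y_p(G)$ and the all-heavy terms sum to $Y_q(G)$.

\section{Zeros under a negative bias}\label{sec:zeros}

\begin{theorem}\label{thm:zeros}
Let $0<c\le1$, and let $f$ be a two-phase signature of arity $d\ge10^{13}c^{-8}$. Suppose that $\Lambda(\Gamma)\le-c|V(\Gamma)|$ for every graph $\Gamma$ of maximum degree at most $d$. Then for every $d$-regular $G$, the polynomial $P_G$ has no zero in
\[
 \mathcal R:=\Big\{z\in\mathbb C:\ |1-z|\le\frac d4(1-|z|)+\frac c{100}\Big\}.
\]
In particular, $f$ is zero-free and $\Holant(f)$ has an FPTAS.
\end{theorem}

The region $\mathcal R$ contains a neighbourhood of $[0,1]$ and the disc $|z|\le1-8/d$. It is contained in the disc $|z|\le1+c/(25d)$.

We prove a multivariate statement, in which $z^{|X|}$ is replaced by $\prod_{e\in X}w_e$. Call $w$ \emph{admissible} if all weights lie in $\mathcal R$, except that one \emph{exceptional} edge may have any weight of modulus at most $\e^{c/10}$. Fix a $d$-regular $G=(V,E)$ and admissible weights. For $U\subseteq V$ write
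\[
 Z(U):=\sum_{X\subseteq E(U)}\prod_{v\in U}f_{\deg_X(v)}\prod_{e\in X}w_e,\qquad Y(U):=Y_p(G[U];w).
\]
Our goal is to show that $Z(V)\ne0$. Let $u_e:=\max\{|w_e|,1/2\}$.

\begin{lemma}\label{lem:heavy}
For every non-empty $S\subseteq V$,
\[
 Y_q(G[S];1/u)\prod_{e\in E(S)}u_e\le\e^{-3c|S|/4}\,|Y(S)|.
\]
\end{lemma}
\begin{proof}
Apply Lemma~\ref{lem:sparse}(3) to both $Y_q$ and $Y_p$, and use the bound on $\Lambda(G[S])$. The left side is then at most $|Y(S)|\exp\big(-c|S|+\sum_{e\in E(S)}\chi_e\big)$, where
\[
 \chi_e:=\log u_e+\frac{|1/u_e-1|+|1-w_e|}{d}.
\]
If $w_e\in\mathcal R$ and $|w_e|\le1$, then $1-u_e\ge(1-|w_e|)/2$, and so
\[
 \chi_e\le-\frac{1-u_e}{2}+\frac{1-|w_e|}{4}+\frac{c}{100d}\le\frac{c}{100d}.
\]
If $w_e\in\mathcal R$ and $|w_e|>1$, then $u_e\le1+c/(25d)$ and $|1-w_e|\le c/100$, so $\chi_e\le c/(10d)$. The exceptional edge has $\chi_e\le c/10+4/d\le c/5$. As $|E(S)|\le d|S|/2$, the sum of the $\chi_e$ is at most $c|S|/4$.
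\end{proof}

\subsection{Graphs without small cuts}

For a polymer $\gamma$, let $\wt(\gamma):=\prod_{v\in V(\gamma)}f_{\deg_\gamma(v)}\prod_{e\in\gamma}w_e$. We only need polymers in which every vertex is light or heavy. Let $S(\gamma)$ be the set of heavy vertices of $\gamma$.

\begin{lemma}\label{lem:contour}
Suppose that $|\partial I|\ge4$ for every non-empty proper subset $I$ of $V$. For $v\in U\subseteq V$,
\[
 \sum_{\substack{\gamma:\ v\in V(\gamma)\subseteq U\\ \emptyset\ne S(\gamma)\ne V}}|\wt(\gamma)|\,\Big|\frac{Y(U\setminus V(\gamma))}{Y(U-v)}\Big|\,\e^{c|V(\gamma)|/4}\le\frac{2\e}{\sqrt d}.
\]
\end{lemma}
\begin{proof}
Write $S=S(\gamma)$ and $T=V(\gamma)\setminus S$. Split $E(S)\setminus\gamma$ into $B_1$ and $B_0$, where $B_1$ is the union of those connected components that contain an endpoint of an edge of $\partial S$. Let $J:=B_1\cup(\gamma\cap E(T))$. We first sum over all $\gamma$ with given $S$ and $J$. Such a polymer is determined by $B_0$ and $\gamma\cap\partial S$.

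Call a half-edge a \emph{defect} if it is in $\gamma$ and at a vertex of $T$, or if it is not in $\gamma$ and at a vertex of $S$. Each edge of $J\cup B_0$ has two defects, each edge of $\partial S$ has exactly one, and there are no others. Let $S'$ be the set of vertices of $S$ that meet $B_1\cup\partial S$. A vertex with $k$ defects has weight at most $(\theta/d)^{k/2}$ if it is in $T$, and at most $q_0(\theta/d)^{k/2}$ if it is in $S'$. The edge weights contribute at most
\[
 2^{|J|+|\partial S|}\prod_{e\in E(S)}u_e\prod_{e\in B_0}u_e^{-1}.
\]
The set $B_0$ avoids $S'$. Hence the factors $q_0$, the weights of $S\setminus S'$ and the last product together form a term of $Y_q(G[S];1/u)$, and all terms of that sum are non-negative. There are $2^{|\partial S|}$ choices of $\gamma\cap\partial S$. By Lemma~\ref{lem:heavy}, for given $S$ and $J$,
\begin{equation}\label{eq:SJ}
 \sum_\gamma|\wt(\gamma)|\le(2\theta/d)^{|J|}\big(4\sqrt{\theta/d}\big)^{|\partial S|}\e^{-3c|S|/4}|Y(S)|.
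\end{equation}

Setting the weights on $\partial S$ to zero turns $Y(U)$ into $Y(S)Y(U\setminus S)$. So parts (2) and (3) of Lemma~\ref{lem:sparse} give
\[
 \Big|\frac{Y(U\setminus V(\gamma))}{Y(U-v)}\Big|\le\frac{2^{|T|+1}\e^{2|\partial S|/d}}{|Y(S)|}.
\]
Also $|T|\le2|J|+|\partial S|$. Together with \eqref{eq:SJ}, this bounds the contribution of $(S,J)$ to the sum in the lemma by
\begin{equation}\label{eq:SJ2}
 2\e^{-c|S|/2}(32\theta/d)^{|J|}\big(32\sqrt{\theta/d}\big)^{|\partial S|}\le2\,(20d)^{-|J|}\prod_I\e^{-c|I|/2}d^{-|\partial I|/2},
\end{equation}
where $I$ ranges over the vertex sets of the components of $G[S]$.

We now apply Lemma~\ref{lem:cells} with two kinds of cells.
\begin{itemize}
\item Each edge is a cell, of weight $1/(20d)$.
\item Each non-empty connected $I\subsetneq V$ gives a cell of weight $\sqrt d\,\e^{-c|I|/2}d^{-|\partial I|/2}$. It consists of the endpoints of $\partial I$, together with $v$ if $v\in I$.
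\end{itemize}
Since $\gamma$ is connected and each component of $B_1$ meets $\partial S$, the cells of $(S,J)$ form a connected family covering $v$. The family has at least one cell of the second kind, so \eqref{eq:SJ2} is at most $2/\sqrt d$ times its weight.

It remains to check the hypothesis of Lemma~\ref{lem:cells} at a vertex $x$. The edges contribute at most $\e^2/20<1/2$. Let $\delta:=1-\e^{-c/2}\ge c/3$. For any vertex $y$,
\[
 \sum_{I\ni y}\e^{-c|I|/2}\delta^{|\partial I|}\le1.
\]
Indeed, each term is at most the probability that $I$ is the cluster of $y$ in site percolation with parameter $\e^{-c/2}$. The cell of $I$ has at most $2|\partial I|+1$ points, and it contains $x$ only if $I$ contains $x$ or a neighbour of $x$. Since $|\partial I|\ge4$, these cells contribute at most
\[
 (d+1)\,\e\sqrt d\,\Big(\frac{\e^2}{\delta\sqrt d}\Big)^4\le\frac{162\,\e^9}{c^4\sqrt d}<\frac12.\qedhere
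\]
\end{proof}

\begin{lemma}\label{lem:nocut}
Under the hypothesis of Lemma~\ref{lem:contour}, $Z(V)\ne0$.
\end{lemma}
\begin{proof}
Let $Z'(U)$ be $Z(U)$ with the terms removed in which $X$ is a polymer with $S(X)=V$. This changes nothing unless $U=V$. Put $\alpha:=c/4$ and $R(U):=Z'(U)/Y(U)$, so that $R(\emptyset)=1$. We show by induction on $|U|$ that $R(U)=R(U-v)\e^{\zeta}$ with $|\zeta|\le\alpha$, for every $v\in U$.

Expanding by the component of $X$ containing $v$, and using the induction hypothesis, we obtain
\[
 \frac{Z'(U)}{R(U-v)Y(U-v)}=1+\sum_{\substack{\gamma:\ v\in V(\gamma)\subseteq U\\ S(\gamma)\ne V}}\wt(\gamma)\frac{Y(U\setminus V(\gamma))}{Y(U-v)}\,\e^{\zeta_\gamma},\qquad|\zeta_\gamma|\le\alpha|V(\gamma)|.
\]
By \eqref{eq:rec}, the constant $1$ and the terms with $S(\gamma)=\emptyset$ would sum to $Y(U)/Y(U-v)$ if every $\zeta_\gamma$ were zero. As $|\e^{\zeta_\gamma}-1|\le\alpha\e^{|V(\gamma)|}$, Lemma~\ref{lem:sparse} shows that the error is at most $\alpha/100$. By Lemma~\ref{lem:contour}, the other terms contribute at most $2\e/\sqrt d\le\alpha/8$. Dividing by $Y(U)/Y(U-v)$ gives $|R(U)/R(U-v)-1|\le\alpha/2$, which completes the induction.

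Thus $|Z'(V)|\ge\e^{-c|V|/4}|Y(V)|$. The removed terms are all-heavy, so by Lemma~\ref{lem:heavy} their moduli sum to at most $\e^{-3c|V|/4}|Y(V)|$. Hence $Z(V)\ne0$.
\end{proof}

\subsection{General graphs}

\begin{proof}[Proof of Theorem~\ref{thm:zeros}]
We prove by induction on $|V|$ that $Z(V)\ne0$ for all $d$-regular graphs and all admissible weights. We may assume that $G$ is connected. Every cut has even size because $d$ is even. So either Lemma~\ref{lem:nocut} applies, or there is a set $S$ with $\partial S=\{e_1,e_2\}$. Replacing $S$ by its complement if necessary, we may assume that $E(S)$ has no exceptional edge.

Since $f$ vanishes on odd weights, every set $X$ of non-zero weight contains both of $e_1,e_2$ or neither. Add to $G[S]$ a new edge of weight $z$ joining the ends of $e_1$ and $e_2$ in $S$. The resulting $d$-regular graph has partition function $Z_0+zZ_1$ for some $Z_0,Z_1$. By induction, with the new edge as the exceptional one, this is non-zero whenever $|z|\le\e^{c/10}$. Hence $Z_0\ne0$ and $|Z_1/Z_0|<\e^{-c/10}$.

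Form $G'$ from $G-S$ in the same way, and give its new edge the weight $w'=w_{e_1}w_{e_2}Z_1/Z_0$. Then $Z(V)$ is $Z_0$ times the partition function of $G'$. If neither $e_1$ nor $e_2$ is exceptional, then $|w'|\le(1+c/(25d))^2\e^{-c/10}\le1-8/d$, so $w'\in\mathcal R$. Otherwise $|w'|\le1+c/(25d)\le\e^{c/10}$, and the new edge becomes the exceptional one. In both cases the weights of $G'$ are admissible, and the induction is complete.

For the FPTAS we use Barvinok's interpolation \cite[Section 2.2]{Bar16}; see also \cite[Section 3]{GLLZ18}. It states that if a polynomial $P$ of degree $N$ has no zero in a fixed neighbourhood of $[0,1]$, then $P(1)$ can be approximated with relative error $\eps$, in polynomial time, from the first $k=O(\log(N/\eps))$ Taylor coefficients of $\log P$ at $0$.

As in \cite{PR17}, these coefficients can be computed locally, and parallel edges and loops make no difference. For $A\subseteq E$, let $P_A$ be the part of $P_G$ with $X\subseteq A$. Since $f_0=1$, the series $\sum_{B\subseteq A}(-1)^{|A\setminus B|}\log P_B$ is divisible by $z^{|A|}$, and it vanishes when $A$ is disconnected. These series sum to $\log P_G$. So it suffices to enumerate the polymers with at most $k$ edges, which takes polynomial time by \eqref{eq:count}.
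\end{proof}

\section{Subgroup tests and local rules}\label{sec:rules}

A \emph{test} consists of a finite set of generators, a finite set $\mathcal W$ of words in the free group on them, and a family of \emph{accepted} subsets of $\mathcal W$. In a right action of the free group on a finite set, a point $x$ \emph{passes} if $\{g\in\mathcal W:xg=x\}$ is accepted. We use the following result.

\begin{proposition}[\cite{BCLV24,BCV24}]\label{prop:BCLV}
From a Turing machine $M$ one can compute a test and a rational $\lambda_0\in(0,1]$ with the following properties. If $M$ halts, then every point passes in some action on a non-empty finite set. If $M$ does not halt, then in every action on a finite set at least a $\lambda_0$ fraction of the points fail.
\end{proposition}

This is the second main theorem of \cite{BCLV24}, which converts tailored games to subgroup tests, combined with \cite[Theorem 1.1]{BCV24} (stated as Theorem 7.4 in \cite{BCLV24}). A subgroup test there is a distribution over finitely many tests in our sense. We take the conjunction of those with positive probability, which preserves both properties. We may assume that the words of $\mathcal W$ are reduced and non-empty, and that they include the generators.

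\begin{definition}
A \emph{rule set} consists of colours $1,\dots,r$, an integer $m\ge4$, a symmetric irreflexive \emph{compatibility} relation on the colours with no clique larger than $m$, and a \emph{target} $\tau(i,j)\in\{1,\dots,r,\bot\}$ for each compatible pair $\{i,j\}$.

A vertex $v$ of an edge-coloured simple graph $H$ is \emph{satisfied} if it has degree $m$ and the following holds for any two of its edges $vu$ and $vu'$. Their colours $i,j$ are compatible, and $uu'$ is an edge of colour $\tau(i,j)$, or a non-edge if $\tau(i,j)=\bot$. We write $\unsat(H)$ for the number of unsatisfied vertices.
\end{definition}

\begin{lemma}\label{lem:rules}
From $M$ one can compute a rule set, and then from any $\Delta$ a rational $\lambda\in(0,1]$, such that the following hold.
\begin{enumerate}
\item If $M$ halts, then for every $N_0$ there is a non-empty connected $H$ with $\unsat(H)=0$ in which each set of colours that occurs at a vertex occurs at an even number of vertices, and at more than $N_0$ of them.
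\item If $M$ does not halt, then $\unsat(H)\ge\lambda|V(H)|$ for every $H$ of maximum degree at most $\Delta$.
\end{enumerate}
\end{lemma}
\begin{proof}
\emph{The rules.} We first build a simple base graph $B$ from the test of Proposition~\ref{prop:BCLV}. Take one oriented $4$-cycle for each generator, with all these cycles meeting only in a vertex $o$. Add a vertex $*$ adjacent to $o$. Each $g\in\mathcal W$ spells a non-backtracking closed walk $o=b_0,b_1,\dots,b_h=o$ along the $4$-cycles. For each $g$ add new vertices $u_0,\dots,u_h$. Join $u_j$ to $*$ and $b_j$, and for $j\ge1$ also to $u_{j-1}$ and $b_{j-1}$.

The triangles of $B$ that avoid $*$ are exactly the sets $\{u_j,b_{j-1},b_j\}$ and $\{u_{j-1},u_j,b_{j-1}\}$. Call these \emph{mandatory}, together with $\{*,o,u_0\}$ and the triangles $\{*,u_{j-1},u_j\}$. Every edge of $B$ lies in a mandatory triangle. Call $\{*,o,u_h\}$ the \emph{test triangle} of $g$. A \emph{label} is a set of triangles through $*$ that contains all the mandatory ones through $*$, and whose test triangles correspond to an accepted subset of $\mathcal W$.

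Let $m$ be the maximum degree of $B$ plus two. Each vertex of $B$ has $m$ \emph{ports}: its incident edges, and at least two \emph{spare} ports of its own. The colours are the spare ports, the edges avoiding $*$, and the pairs consisting of an edge at $*$ and a label. Two colours are compatible if they come from distinct ports of a common vertex and do not carry different labels.

Suppose two compatible colours come from edges $ab$ and $ac$. If $\{a,b,c\}$ is a triangle that avoids $*$, or belongs to a label carried by one of the two colours, then their target is the colour $bc$. It carries the same label if $bc$ is at $*$. All other targets are $\bot$.

A clique of at least four colours comes from the ports of a single vertex of $B$. So there is no clique larger than $m$, and every satisfied vertex has a well-defined \emph{type} in $V(B)$.

\emph{Proof of (1).} Take an action on a set $X$ in which every point passes. We build a graph on $V(B)\times X$ that has a perfect matching above each edge of $B$. Above each $4$-cycle, use the identity on the first three edges and the generator on the last. For $g\in\mathcal W$ and $x\in X$, let $(b_j,x_j)$ be the lift of the walk of $g$ that starts at $(o,x)$, so that $x_h=xg$. Join $(*,x)$ to $(o,x)$. Join $(u_j,x)$ to $(*,x)$ and $(b_j,x_j)$, and for $j\ge1$ also to $(u_{j-1},x)$ and $(b_{j-1},x_{j-1})$.

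All mandatory triangles lift to triangles. The test triangle of $g$ lifts to a triangle at $(*,x)$ exactly when $xg=x$. So the triangles that close at $(*,x)$ form a label, which we put on the edges at $(*,x)$. Colour the edges by their images in $B$, and let $H_0$ be a connected component.

Take copies of $H_0$ indexed by $\mathbb Z_N$, with $N>\max\{N_0,2m\}$ even. For each even $y$, use the $i$th spare port of each vertex to join its copies $y$ and $y+2i-1$. The new edges lie in no triangle, and the first two spare ports connect all the copies. The resulting graph is as required.

\emph{Proof of (2).} Suppose a satisfied vertex of type $a$ is joined through the port $ab$ to a satisfied vertex. A mandatory triangle $\{a,b,c\}$ shows that the second vertex also has the port $bc$, so its type is $b$. Thus walks in $B$ lift uniquely to $H$ as long as they meet only satisfied vertices.

Let $X$ be the set of satisfied vertices of type $o$. Lifting the $4$-cycle of a generator gives an injective partial map on $X$. Extend it to a permutation. This defines an action on $X$.

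Let $R:=|V(B)|$, and suppose that all vertices within distance $R$ of $x\in X$ are satisfied. We claim that $x$ passes. Let $y$ be the neighbour of $x$ of type $*$. Given $g\in\mathcal W$, let $x=x_0,\dots,x_h=xg$ be the lift of its walk, and let $z_j$ be the neighbour of $y$ of type $u_j$. The mandatory triangles show in turn that $z_0$ is adjacent to $x_0$, and that $z_j$ is adjacent to $z_{j-1}$, to $x_{j-1}$ and to $x_j$, in each case through the corresponding port. Now $z_h$ has only one edge at the port $u_ho$, and it leads to $xg$. Hence the test triangle of $g$ is in the label at $y$ if and only if $xg=x$. By the definition of a label, $x$ passes.

Balls of radius $R$ have at most $\nu:=(\Delta+1)^R$ vertices, so $\lambda_0|X|\le\nu\unsat(H)$. Every vertex is within distance $R$ of $X$ or of an unsatisfied vertex, so $|V(H)|\le\nu(|X|+\unsat(H))$. We may therefore take $\lambda=\lambda_0/(2\nu^2)$.
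\end{proof}

\section{Encoding local rules in a signature}\label{sec:encode}

Fix a rule set, and put
\[
 \mu_i:=5^{i-r}/m\quad(1\le i\le r),\qquad\mu_\bot:=0,\qquad\rho:=\mu_1/100,\qquad\Delta:=\lceil2/\mu_1\rceil.
\]
Let $\Gamma$ have maximum degree at most $d$. Let $dW_{uv}$ be the number of edges between distinct vertices $u$ and $v$, and let $dt_v/2$ be the number of loops at $v$. Define an edge-coloured simple graph $H_\Gamma$ on $V(\Gamma)$, in which $uv$ is an edge of colour $i$ if $|W_{uv}-\mu_i|\le3\rho$. Its maximum degree is at most $\Delta$.

Conversely, we say that $\Gamma$ \emph{realises} an edge-coloured graph $H$ on the same vertices if $\Gamma$ is loopless, each edge of colour $i$ has multiplicity $\lfloor\mu_id\rfloor$ or $\lfloor\mu_id\rfloor+1$ in $\Gamma$, and each non-edge has multiplicity at most one.

\begin{theorem}\label{thm:encode}
From a rule set and a rational $\lambda\in(0,1]$, one can compute a rational $c\in(0,1]$ and a two-phase signature with $d\ge10^{13}c^{-8}$ and $\lfloor\mu_1d\rfloor>K+3L$, such that the following hold for every $\Gamma$ with $n$ vertices and maximum degree at most $d$.
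\begin{enumerate}
\item If $\unsat(H_\Gamma)\ge\lambda n$, then $\Lambda(\Gamma)\le-cn$.
\item If $\Gamma$ realises a graph $H$ with $\unsat(H)=0$, then $\Lambda(\Gamma)\ge cn$.
\end{enumerate}
\end{theorem}

We will choose, in this order, a small $\eps$, a large $A$, a polynomial $\Psi$, a small $\eta$, and then $K$, $L$ and $d$. We always take $d\ge1/\eps$ and $d>12/\rho$. Unless stated otherwise, implied constants in this section depend only on the rule set and are computable from it.

\subsection{A dilute spin system}

Let $\beta:=\theta/4$. Define the sequence $a$ by $a_0=1$, $a_k=2\eps\beta^{k/2}$ for even $k\ge2$, and $a_k=0$ for odd $k$. These are the moments of $\sqrt\beta\,\sigma$, where $\sigma$ takes each of the values $\pm1$ with probability $\eps$ and is $0$ otherwise. Taking independent copies $\sigma_v$ and expanding the product below, we get
\[
 Y_a(\Gamma)=\E\prod_{uv\in E(\Gamma)}(1+\beta\sigma_u\sigma_v/d).
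\]
So $Y_a$ is the partition function of a spin system with positive weights.

Fix a vertex $v$. From now on, $\sigma$ is drawn from the Gibbs distribution of this system on $\Gamma-v$. The \emph{field} at $v$ is
\[
 \xi_v:=h_v+\sqrt{t_v/\beta}\,\mathcal N,\qquad h_v:=\sum_{u\ne v}W_{vu}\sigma_u\in[-1,1],
\]
where $\mathcal N$ is an independent standard Gaussian.

\begin{lemma}\label{lem:field}
Let $\Psi(x)=\sum_k\psi_kx^k$ be an even polynomial, and let $b_k:=k!\,\psi_k\beta^{-k/2}$. Then
\[
 \Phi(v):=\frac{Y_a(\Gamma;v\leftarrow b)}{Y_a(\Gamma)}=(1+O(\eps))\big(\E\Psi(\xi_v)+O_\Psi(1/d)\big),
\]
where the last implied constant is computable from $\Psi$.
\end{lemma}
\begin{proof}
Let $Q(x):=(1+x^2/d)^{dt_v/2}\prod_{u\ne v}(1+\sqrt\beta\,\sigma_ux/d)^{dW_{vu}}$. Summing over the edges at $v$ shows that, for any sequence $b$,
\[
 Y_a(\Gamma;v\leftarrow b)=Y_a(\Gamma-v)\,\E\sum_kb_k\,[x^k]Q(x).
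\]
Uniformly for complex $|x|\le1$, we have $Q(x)=\exp(t_vx^2/2+\sqrt\beta h_vx)+O(1/d)$. The exponential is the expectation of $\exp(\sqrt\beta\,\xi_vx)$ over $\mathcal N$. By Cauchy's estimates, $\E[x^k]Q(x)=\beta^{k/2}\E\xi_v^k/k!+O(1/d)$. Finally, taking $b=a$ in the display gives $Y_a(\Gamma)=(1+O(\eps))Y_a(\Gamma-v)$.
\end{proof}

Call $u$ a \emph{strong} neighbour of $v$ if $W_{vu}\ge\rho/12$. There are at most $12/\rho$ of them, and they include the neighbours of $v$ in $H_\Gamma$. Call $v$ \emph{ordinary} if $t_u\le\eps$ for $u=v$ and for all strong neighbours $u$ of $v$.

\begin{lemma}\label{lem:prob}
Let $v$ be ordinary.
\begin{enumerate}
\item Any $j$ given spins are all non-zero with probability at most $(4\eps)^j$.
\item With probability $1-O(\eps^3)$, we have $\big|\xi_v-\sum_{u\text{ strong}}W_{vu}\sigma_u\big|\le\rho/2$.
\item Let $u\ne u'$ be strong neighbours of $v$, and let $s,s'\in\{\pm1\}$. Then
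\begin{align*}
 \Pr[\sigma_u=s,\text{ all other strong neighbours have spin }0]&=\eps(1+O(\eps)),\\
 \Pr[\sigma_u=s,\ \sigma_{u'}=s',\text{ all other strong neighbours have spin }0]&=\eps^2\e^{\beta ss'W_{uu'}}(1+O(\eps)).
\end{align*}
\end{enumerate}
\end{lemma}
\begin{proof}
Conditioned on all other spins, a spin is non-zero with probability at most $2\eps\e^\beta/(1-2\eps)\le4\eps$. This gives (1).

For (2), put $y_u:=W_{vu}|\sigma_u|$ for the neighbours $u$ that are not strong. Each $y_u$ is less than $\rho/12$. If $\sum_uy_u>\rho/3$, then the sum of $y_uy_{u'}y_{u''}$ over ordered triples of distinct vertices is at least $(\rho/6)^3$. By (1), that sum has mean at most $(4\eps)^3$, so this event has probability $O(\eps^3)$. The Gaussian term has variance at most $\eps/\beta$. By its sixth moment, it exceeds $\rho/6$ in modulus with probability $O(\eps^3)$.

For (3), condition on all spins other than $\sigma_u$ and $\sigma_{u'}$. Since $t_u,t_{u'},1/d\le\eps$, the conditional probability of $(s,s')$ is
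\[
 \eps^2\exp\Big(\beta ss'W_{uu'}+O\Big(\eps+\sum_{x\ne u,u',v}(W_{ux}+W_{u'x})|\sigma_x|\Big)\Big).
\]
The sum over $x$ is at most $2$, and has mean $O(\eps)$ by (1). The other strong neighbours all have spin $0$ with probability $1-O(\eps)$. This proves the second estimate, and the first is proved in the same way.
\end{proof}

\subsection{Reading the rules from the field}

Define the \emph{score} of $v$ by
\[
 F(v):=\deg_{H_\Gamma}(v)-\sum_{\{u,u'\}}\pi(u,u'),
\]
where the sum is over pairs of neighbours of $v$ in $H_\Gamma$. If $vu$ and $vu'$ have compatible colours $i$ and $j$, then
\[
 \pi(u,u'):=\frac1m\cosh\big(\beta(W_{uu'}-\mu_{\tau(i,j)})\big).
\]
Otherwise $\pi(u,u'):=2$. Put $F^*:=(m+1)/2$ and $\kappa_0:=4\beta^2\rho^2/m$.

\begin{lemma}\label{lem:score}
We always have $F(v)\le F^*$. If $v$ is unsatisfied in $H_\Gamma$, then $F(v)\le F^*-\kappa_0$.
\end{lemma}
\begin{proof}
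Discarding a neighbour that belongs to an incompatible pair raises the score by at least $1$. So we may assume that the colours at $v$ form a clique, of size $j\le m$. The score is then at most $j-\binom j2/m$. This expression equals $F^*$ for $j=m$, and is at most $F^*-1/m$ for $j<m$. If $j=m$ and $v$ is unsatisfied, then $W_{uu'}$ is more than $3\rho$ away from its target value for some pair. This lowers the score by at least $(\cosh(3\beta\rho)-1)/m\ge\kappa_0$.
\end{proof}

We now construct a function of the field whose expectation is close to the score. By the uniqueness of balanced base-$5$ expansions, the numbers $0$, $\pm\mu_i$, $\pm(\mu_i+\mu_j)$ for $i\le j$, and $\pm(\mu_i-\mu_j)$ for $i<j$ are distinct multiples of $\mu_1=100\rho$. They lie in $[-1/2,1/2]$. Let $\Psi_0$ be the even, continuous, piecewise linear function that is zero except as follows.
\begin{itemize}
\item It equals $1/(2\eps)$ within $\rho$ of $\pm\mu_i$, and falls to zero at distance $2\rho$.
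\item For compatible $i,j$, it equals $-\e^{-\beta\mu_{\tau(i,j)}}/(4m\eps^2)$ within $7\rho$ of $\pm(\mu_i+\mu_j)$, and $-\e^{\beta\mu_{\tau(i,j)}}/(4m\eps^2)$ within $7\rho$ of $\pm(\mu_i-\mu_j)$. It returns to zero at distance $8\rho$.
\item For incompatible $i,j$, including $i=j$, it equals $-1/\eps^2$ within $7\rho$ of $\pm(\mu_i+\mu_j)$, and returns to zero at distance $8\rho$.
\item It equals $-A$ for $|x|\ge3$, and is linear on $[2,3]$ and on $[-3,-2]$.
\end{itemize}

\begin{lemma}\label{lem:read}
If $v$ is ordinary, then $\E\Psi_0(\xi_v)\le F(v)+O(\eps)$. If $\Gamma$ realises a graph $H$ with $\unsat(H)=0$, then $\E\Psi_0(\xi_v)\ge F^*-O(\eps)$ for every $v$.
\end{lemma}
\begin{proof}
Let $\mathcal E$ be the event in Lemma~\ref{lem:prob}(2). The positive part of $\Psi_0$ is at most $1/(2\eps)$. The outcomes in which $\mathcal E$ fails, or at least two strong neighbours have non-zero spin, have probability $O(\eps^2)$. So they contribute $O(\eps)$ to its expectation. In any other outcome, $\Psi_0(\xi_v)>0$ requires a single strong neighbour $u$ with non-zero spin, and $|W_{vu}-\mu_i|\le3\rho$ for some $i$. By Lemma~\ref{lem:prob}(3), the positive part has expectation at most $\deg_{H_\Gamma}(v)+O(\eps)$.

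For the negative part, let $vu$ and $vu'$ be edges of $H_\Gamma$ with colours $i$ and $j$. Consider the event that $\mathcal E$ holds and $u,u'$ are the only strong neighbours with non-zero spin. These events are disjoint for different pairs. On this event, $\xi_v$ is within $7\rho$ of $\sigma_u\mu_i+\sigma_{u'}\mu_j$. If $i$ and $j$ are compatible, then by Lemma~\ref{lem:prob} the event contributes
\[
 -\frac1{2m}\Big(\e^{\beta(W_{uu'}-\mu_{\tau(i,j)})}+\e^{-\beta(W_{uu'}-\mu_{\tau(i,j)})}\Big)+O(\eps)=-\pi(u,u')+O(\eps).
\]
If they are incompatible, it contributes at most $-2\e^{\beta W_{uu'}}+O(\eps)\le-2+O(\eps)$. Dropping all other negative contributions proves the upper bound.

Now suppose that $\Gamma$ realises $H$ and $\unsat(H)=0$. Then every vertex is ordinary, $\xi_v\in[-1,1]$, and the strong neighbours of $v$ are its $m$ neighbours in $H$. Every $W_{vu}$ and $W_{uu'}$ is within $1/d$ of its prescribed value. On $\mathcal E$, the outcomes with no, one and two non-zero strong neighbours contribute $0$, $m+O(\eps)$ and $-\binom m2/m+O(\eps)$, respectively. The remaining outcomes have probability $O(\eps^3)$, and $|\Psi_0|=O(\eps^{-2})$ on $[-1,1]$. The total is $F^*+O(\eps)$.
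\end{proof}

\subsection{The two phases}

\begin{proof}[Proof of Theorem~\ref{thm:encode}]
Put $\kappa:=\lambda\kappa_0$ and $F_0:=F^*-\kappa/2$. Given rational $\eps$ and $A$, compute an even polynomial $\Psi$ with rational coefficients such that
\[
 \Psi\le\Psi_0-F_0\ \text{ on }\mathbb R,\qquad\Psi\ge\Psi_0-F_0-\eps\ \text{ on }[-1,1].
\]
To do so, approximate $\Psi_0-F_0-\eps/2$ within $\eps/4$ on $[-2,2]$, and subtract a sufficiently high even power of $2x/3$. Define $b$ and $\Phi$ as in Lemma~\ref{lem:field}. We will take $d$ so large that the term $O_\Psi(1/d)$ there has modulus at most $\eps$.

Choose $\eps$ small enough that $\|a-\one\|\le1/8$, that the factor $1+O(\eps)$ in Lemma~\ref{lem:field} lies in $[1/2,2]$, and that Lemmas~\ref{lem:field}, \ref{lem:score} and~\ref{lem:read} give the following bounds:
\begin{itemize}
\item $\Phi(v)\le5\kappa/8$ for every ordinary $v$;
\item $\Phi(v)\le5\kappa/8-\kappa_0$ for every ordinary $v$ that is unsatisfied in $H_\Gamma$;
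\item $\Phi(v)\ge3\kappa/8$ for every $v$, if $\Gamma$ realises a graph with no unsatisfied vertex.
\end{itemize}
This choice does not depend on $A$.

Next consider the vertices that are not ordinary. Since $\Psi_0\le1/(2\eps)$, every vertex has $\Phi(v)\le1/\eps$. If $t_v>\eps$, then $\Pr[|\xi_v|\ge3]\ge\Pr[|\mathcal N|\ge4\sqrt{\beta/\eps}]>0$. So we can choose $A$ such that
\[
 \Phi(v)\le-1-\frac{12}{\rho}\Big(1+\frac1\eps\Big)\qquad\text{whenever }t_v>\eps.
\]
Each such $v$ has at most $12/\rho$ strong neighbours. Hence the sum of $\Phi$ over the vertices that are not ordinary is at most minus their number. As $\kappa_0\le1$, every $\Gamma$ satisfies
\begin{equation}\label{eq:Db}
 D(b)=\sum_v\Phi(v)\le\frac58\kappa n-\kappa_0\unsat(H_\Gamma).
\end{equation}

For a small rational $\eta\in(0,1]$ and a large even $K\ge\deg\Psi$, put $L:=2K+2$. Let $p$ be $a$ truncated after index $L$. Let $q$ be $\eta b$ plus the truncation of $a$ after index $K$. Since $a_k>0$ for all even $k$, the sequence $q$ is non-negative once $\eta$ is small, whatever the value of $K$. The discarded tails of $a$ have norm at most $2^{-K}$. So for small $\eta$ and large $K$, both $p$ and $q$ are sparse, and Lemma~\ref{lem:sparse}(4) gives
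\[
 \Lambda(\Gamma)=\eta D(b)+O\big(n(\eta^2\|b\|^2+2^{-K})\big).
\]
Choose $\eta$, and then $K$, so that the error is at most $\eta\kappa n/8$. These choices do not depend on $d$.

Set $c:=\eta\kappa/4$. In case (1), \eqref{eq:Db} gives $D(b)\le-3\kappa n/8$, so $\Lambda(\Gamma)\le-cn$. In case (2), $D(b)\ge3\kappa n/8$, so $\Lambda(\Gamma)\ge cn$. Finally, choose an even $d$ that meets all the lower bounds imposed above and in the statement.
\end{proof}

\section{Hardness under a positive bias}\label{sec:hard}

A \emph{bundle} is a maximal set of more than $K+3L$ parallel edges. A \emph{block} is a loopless $d$-regular graph whose bundles connect all of its vertices and include three vertex-disjoint bundles. A light vertex and a heavy vertex can be joined by at most $K+L$ edges. So in any term of non-zero weight, all vertices of a block are in the same phase. This remains true if up to $2L$ edges are removed from each bundle and the freed half-edges are attached elsewhere.

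\begin{theorem}\label{thm:hard}
Let $f$ be a two-phase signature and let $c>0$. Suppose there are arbitrarily large blocks $G^+$ with $\Lambda(G^+)\ge c|V(G^+)|$, and arbitrarily large blocks $G^-$ with $\Lambda(G^-)\le-c|V(G^-)|$. Then $f$ is not zero-free, and for some $C>1$ it is NP-hard to approximate $Z(G)$ within a factor $C^{|V(G)|}$ on loopless graphs.
\end{theorem}
\begin{proof}
\emph{Zeros.} We use the argument of Yang and Lee \cite{YL52}. Suppose that $f$ is zero-free on an open rectangle $\Omega$ with $[0,1]\subset\Omega\subset\{|z|\le2\}$. For a block $G^+$ with $n$ vertices, let
\[
 g(z):=\frac1n\log\frac{P_{G^+}(z)}{Y_p(G^+;z)},\qquad g(0)=0,
\]
where all edge weights equal $z$. By Lemma~\ref{lem:sparse}(2), these functions are holomorphic on $\Omega$ and their real parts are uniformly bounded above. So they form a normal family.

For $0<z<1$, the difference $P_{G^+}(z)-Y_p(G^+;z)$ consists of the all-heavy terms, and is at most $(2^{1+d/2}z^{(d-K)/2})^n$. Also $Y_p(G^+;z)\ge1$. Thus $g\to0$ on a short real interval as $n\to\infty$, and by Vitali's theorem $g\to0$ throughout $\Omega$. But $g(1)\ge\Lambda(G^+)/n\ge c$, a contradiction.

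\emph{The reduction.} There is a constant $\delta>0$ such that it is NP-hard to approximate the independence number $\alpha(Q)$ of an $N$-vertex cubic graph $Q$ within an additive error $\delta N$ \cite{AK00}. Fix blocks $G^+$ and $G^-$ with $-\Lambda(G^-)\ge\Lambda(G^+)=:\Lambda^+$, where $\Lambda^+$ is a large constant to be chosen.

Take a copy of $G^+$ for each vertex $x$ of $Q$. Assign three disjoint bundles in it to the three edges at $x$, and remove $L$ edges from each. For each edge $xy$ of $Q$, take a copy of $G^-$ and remove $2L$ edges from one bundle, with ends $s$ and $t$. Let $s_x,t_x$ and $s_y,t_y$ be the ends of the two bundles assigned to $xy$. Join $s$ to each of $s_x$ and $s_y$ by $L$ edges, and join $t$ to each of $t_x$ and $t_y$ by $L$ edges. The resulting graph $G$ is loopless and $d$-regular, and has $O(N)$ vertices. Call the ends of the altered bundles \emph{terminals}.

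Group the terms of $Z(G)$ by the phases of the blocks. Let $I\subseteq V(Q)$ and $J\subseteq E(Q)$ index the heavy blocks. If $x,y\in I$, then the vertex $s$ in the block of $xy$ has degree at least $2(L-K)>L$. So $J\supseteq E(I)$. Put
\[
 Z_0:=Y_p(G^+)^NY_p(G^-)^{3N/2}.
\]
In the next two paragraphs, implied constants depend only on $f$, and not on the blocks.

We first bound the total weight of the group $(I,J)$ from above. Fix the values of all edges at terminals. There are $\e^{O(N)}$ choices, and each terminal has weight at most $2$. Consider one block, and let $a\in\{p,q\}$ correspond to its phase. Call an edge between non-terminals a defect if its value disagrees with the phase. A non-terminal with $k$ such defects has weight at most $a_0(\theta/d)^{k/2}$. By \eqref{eq:count}, the components of defects that meet a neighbour of a terminal contribute a factor of at most $\e^{6d}$. The rest contributes at most $Y_a$ of the block without its terminals. By Lemma~\ref{lem:sparse}(2), this is within a constant factor of $Y_a$ of the original block. So the group has weight at most
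\[
 Z_0\exp\big(\Lambda^+(|I|-|J|)+O(N)\big)\le Z_0\exp\big(\Lambda^+\alpha(Q)+O(N)\big),
\]
because $|I|-|E(I)|\le\alpha(Q)$. There are $\e^{O(N)}$ groups.

For a lower bound, let $I$ be a maximum independent set and let $J=\emptyset$. Choose all edges at the terminals of heavy blocks, and no other edges at terminals. The terminals in the copies of $G^-$ then have degree $0$ or $L$, and $f_L>0$. Summing over the remaining edges and using Lemma~\ref{lem:sparse}(2) gives weight at least $Z_0\exp(\Lambda^+\alpha(Q)-O(N))$.

Altogether, $|\log(Z(G)/Z_0)-\Lambda^+\alpha(Q)|\le C_0N$, where $C_0$ depends only on $f$. Choose $\Lambda^+>(C_0+2)/\delta$. Then an approximation of $Z(G)$ within a factor $\e^N$ determines $\alpha(Q)$ within $\delta N$.
\end{proof}

\section{Proof of main theorems}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Given $M$, compute the rule set of Lemma~\ref{lem:rules}. Compute $\Delta$ as in Section~\ref{sec:encode}, and the corresponding $\lambda$. Let $f$ and $c$ be given by Theorem~\ref{thm:encode}. The entries of $f$ are non-negative rationals. Clearing denominators changes neither the zeros nor the complexity.

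Suppose that $M$ does not halt. Then $\unsat(H_\Gamma)\ge\lambda|V(\Gamma)|$ for every $\Gamma$ of maximum degree at most $d$. So $\Lambda(\Gamma)\le-c|V(\Gamma)|$ for all such $\Gamma$, and Theorem~\ref{thm:zeros} applies.

Suppose that $M$ halts. Take an arbitrarily large $H$ from Lemma~\ref{lem:rules}(1), with $N_0\ge d$. Replace each edge of colour $i$ by $\lfloor\mu_id\rfloor$ parallel edges. As $\mu_i\le1/m$, all degrees are at most $d$, and the degree of a vertex depends only on its set of colours. The vertices with a given set of colours form a class of even size greater than $d$. So we can add a simple regular graph on each class to bring all degrees to $d$. The result $G^+$ is a block that realises $H$. By Theorem~\ref{thm:encode}(2), $\Lambda(G^+)\ge c|V(G^+)|$.

Let $G^-$ be a long cycle in which each edge has multiplicity $d/2$. It is a block. Since $\mu_i\le1/4$, the graph $H_{G^-}$ has no edges, so all of its vertices are unsatisfied. By Theorem~\ref{thm:encode}(1), $\Lambda(G^-)\le-c|V(G^-)|$. Theorem~\ref{thm:hard} completes the proof.
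\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:undec}]
If $M$ halts, an FPTAS for the problem of Theorem~\ref{thm:main} would give $\mathrm P=\mathrm{NP}$. An FPRAS would give $\mathrm{NP}\subseteq\mathrm{BPP}$, and hence $\mathrm{NP}=\mathrm{RP}$. So under the stated assumptions, $f$ belongs to each of the three sets if and only if $M$ does not halt. The set of non-halting machines is not recursively enumerable.
\end{proof}

\begin{remark}
The construction uses parallel edges in an essential way. If the binary equality $[1,0,1]$ is allowed alongside $f$, then the complexity statements also hold for simple graphs, by subdividing every edge of the hard instances.
\end{remark}

The arity of our signatures grows with the machine. We do not know whether approximability is decidable for each fixed arity, as it is for arity three by \cite{GLLZ18,Ope26}. We also do not know whether it is decidable for a single signature on simple graphs, or for signatures with entries in $\{0,1\}$.

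\begin{thebibliography}{BCLV24}

\bibitem[AK00]{AK00} P. Alimonti and V. Kann. Some APX-completeness results for cubic graphs. \emph{Theoret. Comput. Sci.} 237 (2000), 123--134.

\bibitem[Bar16]{Bar16} A. Barvinok. \emph{Combinatorics and Complexity of Partition Functions}. Springer, 2016.

\bibitem[BCLV24]{BCLV24} L. Bowen, M. Chapman, A. Lubotzky and T. Vidick. The Aldous--Lyons conjecture I: Subgroup tests. arXiv:2408.00110.

\bibitem[BCV24]{BCV24} L. Bowen, M. Chapman and T. Vidick. The Aldous--Lyons conjecture II: Undecidability. arXiv:2501.00173.

\bibitem[BG18]{BG18} M. Backens and L. A. Goldberg. Holant clones and the approximability of conservative holant problems. arXiv:1811.00817.

\bibitem[CFF+22]{CFF22} K. Casel, P. Fischbeck, T. Friedrich, A. G\"obel and J. A. G. Lagodzinski. Zeros and approximations of Holant polynomials on the complex plane. \emph{Comput. Complexity} 31 (2022).

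\bibitem[CG24]{CG24} Z. Chen and Y. Gu. Fast sampling of $b$-matchings and $b$-edge covers. In \emph{SODA}, 2024.

\bibitem[CGW16]{CGW16} J.-Y. Cai, H. Guo and T. Williams. A complete dichotomy rises from the capture of vanishing signatures. \emph{SIAM J. Comput.} 45 (2016), 1671--1728.

\bibitem[CLX11]{CLX11} J.-Y. Cai, P. Lu and M. Xia. Computational complexity of Holant problems. \emph{SIAM J. Comput.} 40 (2011), 1101--1132.

\bibitem[DGJ10]{DGJ10} M. Dyer, L. A. Goldberg and M. Jerrum. An approximation trichotomy for Boolean \#CSP. \emph{J. Comput. System Sci.} 76 (2010), 267--277.

\bibitem[Dob96]{Dob96} R. L. Dobrushin. Estimates of semi-invariants for the Ising model at low temperatures. \emph{Amer. Math. Soc. Transl. Ser. 2} 177 (1996), 59--81.

\bibitem[GLLZ18]{GLLZ18} H. Guo, C. Liao, P. Lu and C. Zhang. Zeros of Holant problems: locations and algorithms. arXiv:1807.09129.

\bibitem[HLQZ25]{HLQZ25} K. He, Z. Li, G. Qiu and C. Zhang. FPTAS for Holant problems with log-concave signatures. In \emph{SODA}, 2025.

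\bibitem[HLZ16]{HLZ16} L. Huang, P. Lu and C. Zhang. Canonical paths for MCMC: from art to science. In \emph{SODA}, 2016.

\bibitem[HPR20]{HPR20} T. Helmuth, W. Perkins and G. Regts. Algorithmic Pirogov--Sinai theory. \emph{Probab. Theory Related Fields} 176 (2020), 851--895.

\bibitem[JS89]{JS89} M. Jerrum and A. Sinclair. Approximating the permanent. \emph{SIAM J. Comput.} 18 (1989), 1149--1178.

\bibitem[JS93]{JS93} M. Jerrum and A. Sinclair. Polynomial-time approximation algorithms for the Ising model. \emph{SIAM J. Comput.} 22 (1993), 1087--1116.

\bibitem[KP86]{KP86} R. Koteck\'y and D. Preiss. Cluster expansion for abstract polymer models. \emph{Comm. Math. Phys.} 103 (1986), 491--498.

\bibitem[LLY13]{LLY13} L. Li, P. Lu and Y. Yin. Correlation decay up to uniqueness in spin systems. In \emph{SODA}, 2013.

\bibitem[LM26]{LM26} C. Liu and B. Meng. A simplified proof of the FPRAS for counting perfect matchings. arXiv:2610.26803.

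\bibitem[LMW26]{LMW26} C. Liu, B. Meng and J. Wang. A full complexity dichotomy for complex-valued Boolean Holant problems. arXiv:2610.00081.

\bibitem[LW18]{LW18} J. Lin and H. Wang. The complexity of Boolean Holant problems with nonnegative weights. \emph{SIAM J. Comput.} 47 (2018), 798--828.

\bibitem[McQ13]{McQ13} C. McQuillan. Approximating Holant problems by winding. arXiv:1301.2880.

\bibitem[Ope26]{Ope26} OpenAI. A fully polynomial randomized approximation scheme for perfect matchings in general graphs. Preprint, github.com/openai/math, 2026.

\bibitem[PR17]{PR17} V. Patel and G. Regts. Deterministic polynomial-time approximation algorithms for partition functions and graph polynomials. \emph{SIAM J. Comput.} 46 (2017), 1893--1919.

\bibitem[SS14]{SS14} A. Sly and N. Sun. Counting in two-spin models on $d$-regular graphs. \emph{Ann. Probab.} 42 (2014), 2383--2416.

\bibitem[Val08]{Val08} L. G. Valiant. Holographic algorithms. \emph{SIAM J. Comput.} 37 (2008), 1565--1594.

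\bibitem[YL52]{YL52} C. N. Yang and T. D. Lee. Statistical theory of equations of state and phase transitions. I. Theory of condensation. \emph{Phys. Rev.} 87 (1952), 404--409.

\end{thebibliography}

\end{document}
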